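\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{Claim}{Claim}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{lemA}{Lemma A}
\numberwithin{equation}{section}

\newcommand{\Diff}{\operatorname{Diff}^\infty(M)}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Variation of entropy]{Variation of entropy for smooth diffeomorphisms in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We look for the mechanisms which change the topological entropy of $C^\infty$ diffeomorphisms of a closed manifold of arbitrary dimension. We show that a connected $C^\infty$ open set on which the entropy is not constant contains a diffeomorphism with a homoclinic tangency, a heterodimensional cycle, or a nonhyperbolic ergodic measure of maximal, positive entropy. The proof follows exponentially many periodic orbits until they degenerate. Their number leaves room for connecting perturbations which are small in the $C^\infty$ topology.
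\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed manifold of dimension $d\geq2$ and let $\Diff$ be its group of smooth diffeomorphisms with the $C^\infty$ topology. This paper concerns the causes of variation of the topological entropy $h_{top}$ on $\Diff$. We begin with what is known.

The entropy is upper semicontinuous on $\Diff$ by the works of Y.~Yomdin \cite{Y87} and S.~Newhouse \cite{New}. By A.~Katok's horseshoe theorem \cite{Kat,ACW} it is lower semicontinuous at any diffeomorphism with a hyperbolic ergodic measure of maximal entropy. It is therefore continuous on surfaces, whereas in higher dimensions it may jump \cite{Mis}.

In finite smoothness D.~Burguet bounded the jumps of entropy for interval maps \cite{B15} and for surface diffeomorphisms \cite{B24}. He asked in \cite{B15} whether every discontinuity point in $C^r([0,1])$ is a limit of maps with homoclinic tangencies. This is an instance of a general expectation: the entropy should change, continuously or not, only through homoclinic bifurcations. Recall that a \emph{homoclinic tangency} is a nontransverse intersection of the stable and unstable manifolds of a hyperbolic periodic orbit. A \emph{heterodimensional cycle} is a pair of hyperbolic periodic orbits with different \emph{indices} (unstable dimensions) such that the unstable manifold of each meets the stable manifold of the other. J.~Palis conjectured \cite{Pal} that away from these two bifurcations the hyperbolic diffeomorphisms are dense, and near those the entropy is constant.

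The main results in this direction use the $C^1$ topology. E.~Pujals and M.~Sambarino \cite{PS} proved that a smooth surface diffeomorphism near which the entropy is not constant is a $C^1$ limit of diffeomorphisms with tangencies. In any dimension, diffeomorphisms $C^1$ far from tangencies are entropy expansive \cite{LVY}, and those $C^1$ far from both bifurcations are approximated by essentially hyperbolic ones \cite{CP}. These works rely on $C^1$ perturbation lemmas, such as that of J.~Franks \cite{Fr}, which are not available in higher topologies.

We work in the $C^\infty$ topology and in any dimension, with no assumption of domination. An invariant measure is called \emph{maximal} if its entropy equals $h_{top}$. An ergodic measure is \emph{hyperbolic} if it has no zero Lyapunov exponent, and its index is the number of its positive exponents.

\begin{mainthm}
Let $\mathcal U\subset\Diff$ be a connected open set on which $h_{top}$ is not constant. Then $\mathcal U$ contains a diffeomorphism with
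\begin{itemize}
\item a homoclinic tangency, or
\item a heterodimensional cycle, or
\item positive entropy and a nonhyperbolic ergodic maximal measure.
\end{itemize}
\end{mainthm}

It follows from a local statement, valid at \emph{every} member of a generic family with any number of parameters.

\begin{thm}\label{fam}
For each $p\geq0$ there is a residual set of smooth families $(f_t)_{t\in[0,1]^p}$ in $\Diff$ with the following property. Let $f$ be a member of the family with positive entropy, all of whose ergodic maximal measures are hyperbolic. Then either $h_{top}$ is constant on a neighborhood of $f$ in $\Diff$, or $f$ is a $C^\infty$ limit of diffeomorphisms with a homoclinic tangency or a heterodimensional cycle.

If the ergodic maximal measures of $f$ all have the same index, cycles may be omitted from the conclusion.
\end{thm}

Let $\lambda_q(f)=\lim_n\frac1n\log\|\wedge^qDf^n\|_\infty$. D.~Burguet, G.~Liao and Y.~Tong \cite{BLT} call $f$ \emph{entropy-dominant} if $h_{top}(f)$ exceeds the second largest of $\lambda_0(f),\dots,\lambda_{d-1}(f)$. This open class contains the surface diffeomorphisms with positive entropy and the products of standard maps with large parameters. They proved that the entropy is continuous on it. On this class a single mechanism remains.

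\begin{cor}\label{dom}
A connected open set of entropy-dominant diffeomorphisms on which $h_{top}$ is not constant contains a diffeomorphism with a homoclinic tangency.
\end{cor}

Our proof does not treat finite smoothness, and it leaves the following point open.

\begin{ques}
Can the third alternative be removed from the Main Theorem?
\end{ques}

Here is the idea. If the entropy decreases along a short arc, then about $e^{nh_{top}}$ orbits of period $n$ must degenerate. They are so numerous that a typical one keeps most of its points $\exp(-(\log n)^2)$ away from all its other points. Near each such point we may prescribe a translation or a linear map of size $\exp(-C(\log n)^2)$ at a small $C^r$ cost. This is enough to link the orbit to fixed saddles and to turn its degeneracy into a tangency or a cycle.

Section 2 contains the counting tools. In Section 3 we show that, generically, a piece of $M$ which is thin in an expanding direction cannot carry full entropy. In Section 4 we deduce that typical orbits of large families are hyperbolic on long windows of time. That step is in the spirit of the entropic continuity of Lyapunov exponents in \cite{BCS,B24,BLT}, with the generic property in place of their assumptions on the dimension or on the size of the entropy. The perturbations are made in Section 5.

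\section{Counting orbits of smooth maps}

We embed $M$ in a Euclidean space. For a map $\psi$ defined on a cube we put $\|\psi\|_r=\max_{1\leq i\leq r}\|D^i\psi\|_\infty$. In this section $X$ is a product of a cube and of copies of $M$, and diffeomorphisms of $X$ fix the cube coordinate.

A \textbf{segment} of length $n$ of a diffeomorphism $F$ is a sequence $(x_1,\dots,x_n)$ with $x_{j+1}=F(x_j)$. This relation defines $x_j$ for all $j\in\mathbb Z$. We give $X^n$ the supremum distance. For $Y\subset X^n$ we let $\cov_\e Y$ be the least number of sets of diameter at most $\e$, called \textbf{cells}, needed to cover $Y$. Throughout the paper
$$\rho_n=\exp\big(-(\log n)^2\big).$$

\subsection{Yomdin theory}
We use the reparametrization lemma of Yomdin and Gromov in the following form \cite{Y87,Gro,Buz}. See also \cite{BLY} for the uniformity in $F$.

\begin{lem}\label{yom}
Let $\mathcal F$ be a $C^\infty$ bounded set of diffeomorphisms of $X$, let $l\geq1$ and $\eta>0$. For every large $r$ there are $\e,C>0$ with the following property. For $F\in\mathcal F$, for $\sigma:[0,1]^l\to X$ with $\|\sigma\|_r\leq1$ and for $z\in X^n$, the set
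$$\{s:\ d(F^j\sigma(s),z_j)\leq\e\text{ for }1\leq j\leq n\}$$
is covered by the images of at most $Ce^{\eta n}$ maps $\theta:[0,1]^l\to[0,1]^l$ such that $\|\theta\|_r\leq1$ and $\|F^j\circ\sigma\circ\theta\|_r\leq1$ for $0\leq j\leq n$.
\end{lem}

\begin{lem}\label{count}
Let $F$ be a smooth diffeomorphism of $X$, let $H\geq h_{top}(F)$ and $\eta>0$. For every small $\e$ there are $\delta,C>0$ such that for all $n$:
\begin{enumerate}
\item[(a)] the set of $\delta$-pseudo-orbits of length $n$ has $\cov_\e\leq Ce^{(H+\eta)n}$;
\item[(b)] the set of those within $3\e$ of a given sequence has $\cov_\e\leq Ce^{\eta n}$.
\end{enumerate}
\end{lem}

\begin{proof}
The tail entropy of $F$ vanishes \cite{Buz}. So for small $\e$ and some large length $N$ both bounds hold for true orbits with $C=1$, with cells of diameter $\e/2$ and with $4\e$ in place of $3\e$. By uniform continuity they hold as stated, with $C=1$, for $\delta$-pseudo-orbits of length $N$. Longer ones are cut into blocks of length $N$.
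\end{proof}

\subsection{Close returns}
The next lemma is a data compression argument, as in \cite{OW}.

\begin{lem}\label{rep}
Let $F$ be a smooth diffeomorphism of $X$, let $H\geq h_{top}(F)$ be positive and let $0<\beta<1$. For every small $\e$, the following holds for all $G$ in a $C^1$ neighborhood of $F$, all large $n$ and all $Z\subset X$ with $\sharp Z\leq n^4$. Let $Y$ be the set of $\rho_n$-pseudo-orbits of $G$ of length $n$ with at least $\beta n$ times $j$ such that $x_j$ is within $3\rho_n$ of $Z$ or of some $x_i$, $i\neq j$. Then
$$\cov_\e Y\leq e^{(H-\beta H/3)n}.$$
\end{lem}

\begin{proof}
Let $\ell=[(\log n)^{3/2}]$, so that $K^\ell\rho_n\to0$ for every constant $K$. Consider first the sequences with $\beta n/2$ times $j$ for which the nearby point is in $Z$ or has $i<j$. Discard the times within $4\ell$ of the ends. For a remaining time $j$, the block $(x_j,\dots,x_{j+\ell-1})$ is $\e$-close to the orbit of a point of $Z$, or to a block ending before time $j$. (If $j-i<\ell$, replace the lag $j-i$ by one of its multiples in $[\ell,2\ell)$.)

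Select disjoint such blocks of total length at least $\beta n/2-o(n)$. There are $n^{O(n/\ell)}=e^{o(n)}$ choices for their positions and for what they copy. Given these data we cover the sequences from left to right, using Lemma \ref{count}(b) on the blocks and Lemma \ref{count}(a) between them. This takes $e^{(H+\eta-\beta H/2+o(1))n}$ cells, and we choose $\eta=\beta H/7$. The other sequences have $\beta n/2$ times with $i>j$, and we cover them from right to left.
\end{proof}

\section{Spread diffeomorphisms}

A \textbf{covector orbit} over an orbit $(x_j)$ of $g$ is a sequence $\omega_j\in T^*_{x_j}M$ with $\omega_{j+1}\circ D_{x_j}g=\omega_j$. For $\psi:[0,1]^d\to M$ and $a>0$, let $Y_N(g,\psi,a)$ be the set of segments of $g$ of length $N$ for which there are $s$ with $x_0=\psi(s)$ and a covector orbit with
$$|\omega_0|=1,\qquad|\omega_0\circ D_s\psi|\leq e^{-aN},\qquad|\omega_N|\leq e^{-aN}.$$
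Thus $\psi$ is thin in a direction which is about to be expanded.

\begin{defi}
A diffeomorphism $f$ is \textbf{spread} if for every $a>0$ there are $c>0$ and $r$ such that, for every $\e>0$, there are arbitrarily large $N$ with
$$\cov_\e Y_N(f,\psi,a)\leq e^{(h_{top}(f)-c)N}\quad\text{whenever }\|\psi\|_r\leq1.$$
\end{defi}

For fixed $N,a,\e$, every $g$ close enough to $f$ in the $C^1$ topology satisfies
\begin{equation}\label{robust}
\cov_{2\e}Y_N(g,\psi,2a)\leq\cov_\e Y_N(f,\psi,a)\quad\text{for all }\psi.
\end{equation}

\begin{prop}\label{generic}
In a generic smooth family $(f_t)_{t\in[0,1]^p}$, every member with positive entropy is spread and has a spread inverse.
\end{prop}

We need a case of Yomdin's quantitative Sard theorem (\cite{Y83}, \cite[Theorem 9.2]{YC}). Let $A:[0,1]^l\to\mathbb R^k$ satisfy $\|A\|_l\leq C$, let $k_0<k\leq l$ and $0<\gamma<1$. Let $\Sigma$ be the set where $DA$ is within $\gamma$ of a linear map of rank at most $k_0$. Then $A(\Sigma)$ is covered by $O(\gamma^{-k_0-1})$ balls of radius $\gamma$, so that
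\begin{equation}\label{sard}
\operatorname{Leb}A(\Sigma)=O(\gamma^{k-k_0-1}),
\end{equation}
with a constant depending only on $l,k,C$.

\begin{proof}[Proof of Proposition \ref{generic}]
Fix a closed rational cube $B\subset[0,1]^p$, rationals $H>0$ and $0<a<1$, and an integer $R\geq1$. The set $\mathcal O$ of families with $h_{top}(f_t)<H$ and $\|Df_t^{\pm1}\|_\infty<e^R$ for all $t\in B$ is open, by upper semicontinuity. Put
$$\beta=\frac a{5R},\qquad c=\frac{\min(\beta H,a)}{10},$$
and fix an integer $r>1+d/c$.

\begin{Claim}
Given $\e>0$ and $N_0$, a dense set of families in $\mathcal O$ admit $N\geq N_0$ with $\cov_{2\e}Y_N(f_t,\psi,a)\leq e^{(H-c)N}$ for all $t\in B$ and $\|\psi\|_r\leq1$.
\end{Claim}

By (\ref{robust}) the same bound, with $2a$ and $4\e$, then holds on an open dense subset of $\mathcal O$. Add to it the complement of $\overline{\mathcal O}$ and intersect over the countably many choices, with $\e$ rational. If a member $f_t$ of a family in this residual set has positive entropy, we may take $H$ as close to $h_{top}(f_t)$ as we like and then $B\ni t$ small. Since $c$ stays bounded below, $f_t$ is spread. Inversion is a homeomorphism of the space of families, so it remains to prove the Claim. We fix a family in $\mathcal O$ and we are free to decrease $\e$. Constants $C$ do not depend on $N$, which is large.

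\medskip
\underline{\textit{Step 1:}} the perturbations.
Let $\rho=\rho_N$ and $\alpha=\exp(-(\log N)^3)$. With a partition of unity we get at most $C\rho^{-d}$ vector fields $X_i$ such that:
\begin{itemize}
\item their supports have diameter at most $\rho/2$ and bounded overlap;
\item their $C^q$ norms are at most $C_q\rho^{-q}$ for all $q$;
\item each unit covector $\omega$ has $|\omega(X_i)|\geq1/C$ for some $i$.
\end{itemize}
Let the $b_i$ be independent and uniform in $[-1,1]$ and put
$$g_{t,b}=\phi_b\circ f_t,\qquad\phi_b(x)=\exp_x\Big(\alpha\sum_ib_iX_i(x)\Big).$$
Then $\phi_b\to\mathrm{id}$ in $C^\infty$, uniformly in $b$, as $N\to\infty$. The map $F(t,x)=(t,f_tx)$ of $B\times M$ has entropy at most $H$. By Lemma \ref{count} we may fix at most $Ce^{(H+a/10)N}$ cells in $M^N$ which cover the segments of all $g_{t,b}$, $t\in B$.

\medskip
\underline{\textit{Step 2:}} reduction to polynomials.
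Let $\delta=e^{-aN}$. Fix finitely many charts $\kappa:\mathbb R^d\to M$ such that the images of the open unit ball cover $M$. Cut $[0,1]^d$ into at most $e^{cN}$ cubes of side at most $\delta^{1/(r-1)}$, and let $\|\psi\|_r\leq1$. On each cube, for some $\kappa$, the map $\kappa^{-1}\circ\psi$ is $C\delta$-close in the $C^1$ norm to a polynomial $P$ of degree less than $r$ with coefficients bounded by $C$. So the segments of $Y_N(g_{t,b},\psi,a)$ coming from this cube satisfy, for some $s\in[0,1]^d$ and $|v|\leq C$,
\begin{equation}\label{thin}
\begin{gathered}
x_0=\kappa(P(s)+\delta v),\\
|\omega_0|=1,\qquad|\omega_0\circ D\kappa\circ D_sP|\leq C\delta,\qquad|\omega_N|\leq\delta.
\end{gathered}
\end{equation}
Let $k_0$ be the dimension of the space of pairs $(t,P)$ and let $k=3(k_0+1)$. Given $b$, call a tuple $(x^1,\dots,x^k)$ of segments of one map $g_{t,b}$, $t\in B$, \emph{exceptional} if:
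\begin{itemize}
\item they satisfy (\ref{thin}) with a common $\kappa$ and a common bounded $P$;
\item each $x^q$ has a time $1\leq j_q\leq\beta N+1$ such that $x^q_{j_q}$ is at distance more than $\rho$ from the $kN-1$ other points of the tuple.
\end{itemize}

\medskip
\underline{\textit{Step 3:}} exceptional tuples are rare.
In an exceptional tuple $|\omega^q_{j_q}|\geq e^{-Rj_q}$. Hence there is $i_q$ such that
$$Q_q=\omega^q_{j_q}\big(\partial_{b_{i_q}}g_{t,b}(x^q_{j_q-1})\big)\quad\text{satisfies}\quad|Q_q|\geq\alpha e^{-aN/5}/C\geq e^{-aN/4}.$$
By the second condition, $\partial_{b_{i_q}}g_{t,b}$ vanishes at every other step of the tuple. In particular the $i_q$ are distinct.

Fix $\kappa$, the indices $i_1,\dots,i_k$, a $k$-tuple of cells, and all the coordinates of $b$ except $b'=(b_{i_1},\dots,b_{i_k})$. Consider
\begin{align*}
G(t,b',(y_q)_q)&=\big(t,b',(g_{t,b}y_q)_q\big),\\
\sigma(t,b',P,(s_q,v_q)_q)&=\big(t,b',(\kappa(P(s_q)+\delta v_q))_q\big).
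\end{align*}
These maps are $C^\infty$ bounded independently of $N$ and of the data just fixed. We cut the domain of $\sigma$ into boundedly many small cubes and apply Lemma \ref{yom}, with a smoothness at least the dimension of this domain. If $\e$ is small, the parameters which give segments in the chosen cells are covered by $Ce^{aN/10}$ maps $\theta$. Along them all the variables, and the points $x^q_N$, have bounded derivatives.

At a point corresponding to an exceptional tuple with these indices, we differentiate $x^q_N$ along $\theta$ and pair the result with $\omega^q_N$. This gives
$$\omega^q_N(dx^q_N)=\omega^q_0(dx^q_0)+Q_q\,db_{i_q}+(\text{a linear form in }dt).$$
The left side is $O(\delta)$. By (\ref{thin}), $\omega^q_0(dx^q_0)$ is a linear form in the differential of the coefficients of $P$, up to $O(\delta)$. Therefore $db'$ is within $Ce^{-3aN/4}$ of a linear map which factors through the $k_0$ coordinates $(t,P)$. By (\ref{sard}), the values of $b'$ at such points have measure at most $Ce^{-akN/2}$ for each $\theta$.

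The expected number of $k$-tuples of cells containing an exceptional tuple is thus at most
$$C\rho^{-dk}\,e^{k(H+a/10)N}\,e^{aN/10}\,e^{-akN/2}\leq e^{k(H-a/4)N}.$$
We fix $b$ for which this number is at most $e^{k(H-a/4)N}$.

\medskip
\underline{\textit{Step 4:}} conclusion.
Assume that the bound of the Claim fails for some $g_{t,b}$ and $\psi$. Then there is a set $S$ of at least $e^{(H-2c)N}$ segments, at mutual distances larger than $\e$, which satisfy (\ref{thin}) with the same $\kappa$ and $P$.

Call $z\in M$ \emph{heavy} if at least $N^{-2}\sharp S$ members of $S$ pass within $\rho$ of $z$. A maximal set $Z$ of heavy points at mutual distances larger than $2\rho$ has at most $N^3$ elements, and every heavy point is within $2\rho$ of $Z$. We apply Lemma \ref{rep} near $F$, noting that $\beta H/3>3c$. At least half of the members of $S$ have a time $j\leq\beta N+1$ at which $x_j$ is neither heavy nor within $\rho$ of another point of the same segment.

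Choose $k$ such members independently and uniformly. They form an exceptional tuple with probability at least $1-2k^2N^{-2}\geq1/2$. This gives at least $2^{-k-1}e^{k(H-2c)N}$ exceptional tuples, no two in the same tuple of cells. As $2c<a/4$, this contradicts Step 3.
\end{proof}

\section{Hyperbolicity along large families of orbits}

In Sections 4 and 5 we fix $f\in\Diff$ such that
\begin{equation}\label{hyp}
\begin{gathered}
h:=h_{top}(f)>0,\qquad f\text{ and }f^{-1}\text{ are spread},\\
\text{all ergodic maximal measures of $f$ are hyperbolic.}
\end{gathered}
\end{equation}
We also fix $R\geq1$ with $\|Df^{\pm1}\|_\infty<e^R$.

\subsection{Typical segments}

\begin{defi}
Let $g_k\to f$ in $\Diff$ and $n_k\to\infty$. For each $k$ let $\mathcal X_k$ be a finite family of segments of length $n_k$, each for its own diffeomorphism $g$. Assume that these $g$ tend to $f$ in $\Diff$ and are within $C^1$ distance $\exp(-n_k^{3/4})$ of $g_k$. The sequence $(\mathcal X_k)$ is \textbf{abundant} if:
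\begin{enumerate}
\item[(i)] $\liminf_k\frac1{n_k}\log\sharp\mathcal X_k\geq h$;
\item[(ii)] for each $\eta>0$ there is $\e>0$ such that, for large $k$, any set of diameter $\e$ contains at most $e^{\eta n_k}$ members of $\mathcal X_k$.
\end{enumerate}
\end{defi}

We usually drop the index $k$, and we put $m=[\sqrt n]$. For a nonzero covector orbit we write $\varphi(j)=\log|\omega_j|$. A time $j$ of a segment is \textbf{isolated} if $d(x_j,x_i)>\rho_n$ for all other $i\in[1,n]$. It is \textbf{$(a,N)$-peaked} if some nonzero covector orbit satisfies, for one of the two choices of signs,
$$\min_{0\leq i\leq3m}\varphi(j\mp i)\leq\varphi(j)-aN\quad\text{and}\quad\varphi(j\pm N)\leq\varphi(j)-aN.$$
The absence of peaks is a finite time analogue, for covectors, of Ma\~n\'e's quasi-Anosov condition \cite{Man}.

\begin{lem}\label{typ}
In an abundant sequence one can choose a member of each $\mathcal X_k$ so that:
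\begin{enumerate}
\item every accumulation point of $\frac1n\sum_{j=1}^n\delta_{x_j}$ is a maximal measure of $f$;
\item all but $o(n)$ times are isolated;
\item for all $a,\beta>0$ there are arbitrarily large $N$ such that, for large $k$, at most $\beta n$ times are $(a,N)$-peaked.
\end{enumerate}
\end{lem}

\begin{proof}
These are countably many conditions. By a diagonal argument it is enough to show that each one holds for a proportion of $\mathcal X_k$ tending to $1$.

(1) Let $\mathcal W$ be a closed convex set of probability measures which contains no maximal measure. Suppose that, along a subsequence, a fixed proportion of the empirical measures lies in $\mathcal W$. For each $\eta$, conditions (i) and (ii) give $\e$ and at least $e^{(h-2\eta)n}$ of these segments which are $\e$-separated. We apply Misiurewicz's proof of the variational principle \cite[Theorem 8.6]{Wal} to their orbits in $M^{\mathbb Z}$. It yields an $f$-invariant measure in $\mathcal W$ with entropy at least $h-2\eta$. As $\eta\to0$, this contradicts the upper semicontinuity of the measure theoretic entropy \cite{New}. Finitely many such $\mathcal W$ cover the complement of any open neighborhood of the maximal measures.

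(2) The segments are $\rho_n$-pseudo-orbits of $g_k$. We apply Lemma \ref{rep} with $Z=\emptyset$ and $H=h$, and then (i) and (ii).

(3) We treat the upper signs. The lower ones follow by passing to the inverses. Let $c$ be given by the spread property for $a/4$, and let $\eta=c\beta/20$. Take $r$ large, then $\e$ so small that Lemma \ref{yom} applies to $\{g_k\}$ with $\eta/2$ and that (ii) holds for $2\e$. By (\ref{robust}) there are arbitrarily large $N$ such that $2\leq e^{\eta N}$ and, for large $k$ and $\|\psi\|_r\leq1$:
\begin{itemize}
\item the segments of $g_k$ of length $N$ are covered by $e^{(h+\eta)N}$ cells;
\item $Y_N(g_k,\psi,a/2)$ is covered by $e^{(h-c)N}$ cells;
\item for $\psi$ and any cell, Lemma \ref{yom} gives at most $e^{\eta N}$ maps $\theta$.
\end{itemize}
We fix these covers and maps for each $\psi$.

Consider a member with $\beta n/2$ peaked times. Some residue class modulo $N$ contains $\beta n/(2N)$ of them. Cut time into stretches which start in this class and whose common length is a multiple of $N$ close to $n^{2/3}$. On each stretch replace the segment by the $g_k$-orbit of its first point. Points and derivatives change by at most $\exp(-n^{3/4}+O(n^{2/3}))$. So at least $\beta n/(3N)$ times of the class are $(a/2,N)$-peaked for the new orbits and lie more than $3m$ away from the ends of their stretch.

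Number one stretch from $0$. We define maps $\psi_q$ with $\|\psi_q\|_r\leq1$ and points $s_q$ with $\psi_q(s_q)=x_{qN}$. The map $\psi_0$ is taken from a fixed finite family whose images cover $M$. Given $\psi_q$, choose a cell containing $(x_{qN+1},\dots,x_{qN+N})$, from the second cover if possible and from the first otherwise. Then choose one of the maps $\theta$ with $s_q=\theta(s_{q+1})$, and put $\psi_{q+1}=g_k^N\circ\psi_q\circ\theta$.

By construction, for $0\leq i\leq qN$ we have $D_{s_q}\psi_q=D_{x_i}g_k^{qN-i}\circ A$ with $\|A\|\leq1$. Every covector orbit thus satisfies
$$|\omega_{qN}\circ D_{s_q}\psi_q|\leq\min_{0\leq i\leq qN}|\omega_i|.$$
Hence the second cover is used at each of the peaked times above. Counting all the choices, the members under consideration are covered by $e^{(h+3\eta-c\beta/3+o(1))n}$ sets of diameter $2\e$. Since $4\eta<c\beta/3$, we conclude by (i) and (ii).
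\end{proof}

A sequence of segments as in Lemma \ref{typ} whose empirical measures converge is called \textbf{typical}. Every abundant sequence has a subsequence containing a typical one. We denote the limit by $\mu$. Its ergodic components are maximal, hence hyperbolic, so that $TM=E^u\oplus E^s$ at $\mu$-almost every point. Both spaces are nonzero by Ruelle's inequality, but their dimensions may depend on the point.

\subsection{Splittings on windows}
We call \textbf{windows} the intervals $J_q=[qm,(q+1)m]$, $0\leq q<n/m$.

\begin{prop}\label{split}
Consider a typical sequence.
\begin{enumerate}
\item There is $\chi>0$ such that, for large $k$, on more than half of the windows $D_{x_{qm}}g^m$ has no singular value in $[e^{-\chi m},e^{\chi m}]$.
\item There are subspaces $E_j,F_j\subset T_{x_j}M$, invariant under $Dg$ inside each window, such that $\frac1n\sum_j\delta_{(x_j,E_j,F_j)}$ converges to the image $\hat\mu$ of $\mu$ under $x\mapsto(x,E^u(x),E^s(x))$.
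\end{enumerate}
\end{prop}

\begin{proof}
We use the singular value decomposition of the action on covectors across $J_q$. It splits the space of covector orbits as $W^+_q\oplus W^-_q$, where the norm does not decrease across $J_q$ on $W^+_q$ and decreases on $W^-_q$. Put $w_q=\dim W^+_q$. For $qm\leq j<(q+1)m$, let $E_j$ and $F_j$ be the annihilators at time $j$ of $W^+_{q-1}$ and $W^-_{q+1}$ respectively.

Fix a small $\tau>0$. Take $0<\chi<1$ such that all exponents have modulus larger than $20\chi$ on a set of $\mu$-measure larger than $1-\tau$. Let $a\leq\chi/100$ and $\beta=\tau\chi/(100R)$, and let $N$ be large and given by Lemma \ref{typ}(3). By Oseledets' theorem the open condition
\begin{equation}\label{steep}
\max\big(\varphi(j-N),\varphi(j+N)\big)>\varphi(j)+16\chi N\quad\text{for all }\omega\neq0
\end{equation}
has $\mu$-measure larger than $1-\tau$. For large $k$ it thus holds at all but $\tau n$ times. Call a window \emph{good} if (\ref{steep}) holds at half of its times and it contains at most $\chi m/(100R)$ peaked times. The proportion of bad windows is at most $4\tau$.

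For an interval $J$ put $V^\pm(J)=\frac1N\sum_{j\in J}(\varphi(j+N)-\varphi(j))^\pm$. The increase of $\varphi$ across $J$ is $V^+(J)-V^-(J)+O(RN)$, and $RN=o(m)$. On a good window (\ref{steep}) gives
\begin{equation}\label{var}
V^+(J_q)+V^-(J_q)\geq3\chi m.
\end{equation}
Moreover, if $J$ lies in a good window and $\varphi(j+N)\geq\varphi(j)-aN$ at every time of $J$ which is not peaked, then $V^-(J)\leq\chi m/50$.

\medskip
\textbf{Fact 1:} If $J_q$ is good and $0\neq\omega\in W^+_q$, then $\varphi((q+1)m)\geq\min_{J_q}\varphi+\chi m$.

Let the minimum be attained at $j_0$. If $j_0\leq j\leq(q+1)m-N$ and $\varphi(j+N)<\varphi(j)-aN$, then also $\varphi(j_0)<\varphi(j)-aN$, so $j$ is peaked. Hence $V^-\leq\chi m/50+o(m)$ after $j_0$. Symmetrically $V^+\leq\chi m/50+o(m)$ before $j_0$. By (\ref{var}) the heights of the two ends above the minimum add up to more than $2\chi m$, and the right end is the higher one.

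\medskip
\textbf{Fact 2:} If $J_{q-1}$ and $J_q$ are good and $0\neq\omega\in W^+_{q-1}$, then $\varphi(j+N)\geq\varphi(j)-aN$ at each $j\in J_q$ which is not peaked, and $\varphi$ increases by at least $2\chi m$ across $J_q$.

By Fact 1, as long as $\varphi(j)\geq\varphi(qm)-\chi m/2$, the value $\varphi(j)$ exceeds $\min_{J_{q-1}}\varphi$ by more than $aN$. So the first assertion holds during this time. The bound $V^-\leq\chi m/50$ then shows that this lasts throughout $J_q$. The second assertion follows from (\ref{var}).

\medskip
The same facts hold for $W^-_{q+1}$ with time reversed. Fact 2 gives $w_{q-1}\leq w_q$ for consecutive good windows, so $w_q$ changes at most $d$ times along a run of good windows. Hence, for all but a proportion $O(\tau)$ of the $q$, the windows $J_{q-1},J_q,J_{q+1}$ are good and $w_{q-1}=w_{q+1}$. The spaces $W^+_{q-1}$ and $W^-_{q+1}$ then have complementary dimensions. They are respectively expanded and contracted by a factor at least $e^{2\chi m}$ across $J_q$. This proves (1).

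Let $\nu$ be an accumulation point of the measures in (2). It is invariant under $Df$, it projects to $\mu$, and it does not depend on $\tau,a,N$. By Fact 2 and duality, the closed conditions
$$\dim E+\dim F=d,\quad\|Df^N|_{TM/E}\|\leq e^{aN},\quad\|Df^{-N}|_{TM/F}\|\leq e^{aN}$$
hold with $\nu$-measure $1-O(\tau)$. Let $N\to\infty$, then $a\to0$, then $\tau\to0$. Almost everywhere the exponents of $TM/E$ are nonpositive, which forces $E\supset E^u$. Likewise $F\supset E^s$. Comparing dimensions we get $\nu=\hat\mu$.
\end{proof}

\subsection{Maximal measures of nearby diffeomorphisms}
As recalled in the introduction, $h_{top}$ is continuous at $f$.

\begin{cor}\label{open}
The ergodic maximal measures of all $g$ near $f$ are hyperbolic.
\end{cor}

\begin{proof}
Otherwise there are $g_k\to f$ with ergodic maximal measures $\mu_k$ having a zero exponent. Fix $k$ and let $n$ be large. On a set of $\mu_k$-measure at least $1/2$, more than half of the windows have a singular value in $[e^{-m/k},e^{m/k}]$. By Katok's entropy formula \cite{Kat}, this set gives a family $\mathcal X_k$ of at least $e^{(h_{top}(g_k)-1/k)n}$ segments which are $\e_k$-separated, where $\e_k$ does not depend on $n$.

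We take $n=n_k\geq k$ so large that $|\log\e_k|\leq n/k$. Each map $\theta$ of Lemma \ref{yom}, applied to charts of $M$, accounts for $O(\e_k^{-d})$ members of $\mathcal X_k$. So $(\mathcal X_k)$ is abundant, and this contradicts Proposition \ref{split}(1).
\end{proof}

\section{Proof of the Main Theorem via periodic orbits}

\subsection{Links with fixed saddles}
Let $\ell=[n^{1/4}]$. We write $p_g$ for the continuation of a hyperbolic periodic point $p$ of $f$.

\begin{lem}\label{link}
Consider a typical sequence and a small $\tau>0$. There are $C,\chi>0$ and a finite set $\mathcal P$ of hyperbolic periodic points of $f$ such that, for large $k$, all but $O(\tau)n$ times $j$ have the following property. There are $p\in\mathcal P$ of index $\dim E_j$ and points $y^+\in W^u_{loc}(p_g)$, $y^-\in W^s_{loc}(p_g)$ with
$$d(g^{\pm i}y^\pm,x_{j\pm i})\leq Ce^{-\chi i}\quad\text{for }0\leq i\leq\ell.$$
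\end{lem}

\begin{proof}
Take $0<\chi<1$ such that the exponents have modulus larger than $3\chi$ outside a set of measure $\tau^2$. Let $A_0$ be the set of times $j$ at which $E_j$ and $F_j$ are complementary, make an angle larger than $\vartheta$, and satisfy
$$\|Dg^N|_{F_j}\|<1,\qquad\|(Dg^N|_{E_j})^{-1}\|<1.$$
Let $A_1\subset A_0$ be the set where these norms are less than $e^{-2\chi N}$. Fix $N$ large and $\vartheta$ small. By Proposition \ref{split}(2), for large $k$ the complements of $A_0$ and $A_1$ have densities at most $\tau^2\chi/R$ and $2\tau^2$. By the maximal inequality, for all but $O(\tau)n$ times $j$ their densities are at most $\tau\chi/R$ and $\tau$ in every interval with endpoint $j$.

Take such a $j$ at distance more than $2\ell$ from the ends of its window, and let $0\leq i\leq i'\leq\ell$. Cutting into blocks of length $N$ and averaging over the $N$ possible phases, we get
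$$\|Dg^{i'-i}|_{F_{j+i}}\|,\ \|(Dg^{i'-i}|_{E_{j+i}})^{-1}\|\leq Ce^{-2\chi(i'-i)+3\tau\chi i'}.$$
The sine of the angle changes by a factor at most $e^{2R}$ at each step, so the angle at time $j+i$ is at least $e^{-2\tau\chi i}/C$. The same estimates hold on $[j-\ell,j]$.

Read $g$ in exponential charts along the orbit, and continue it beyond $\ell$ steps by hyperbolic linear maps. The stable manifold theorem for nonuniformly hyperbolic sequences of maps \cite[Section 7.5]{BP} gives discs $D^s_j$ and $D^u_j$ through $x_j$, tangent to $F_j$ and $E_j$. Their points follow the orbit within $Ce^{-\chi i}$ for $\ell$ steps, forward and backward respectively. Their size and the modulus of continuity of their tangent spaces do not depend on $j$ or $k$.

Now let $x$ be a $\mu$-typical point. By Katok's closing lemma \cite{Kat} there are hyperbolic periodic points $p$ of $f$ arbitrarily close to $x$ whose local unstable and stable manifolds are, in a Lyapunov chart at $x$, graphs of fixed size and small slope over $E^u(x)$ and $E^s(x)$. Take $p$ close enough to $x$. Then $W^u_{loc}(p_g)$ meets $D^s_j$ and $W^s_{loc}(p_g)$ meets $D^u_j$ whenever $k$ is large and $(x_j,E_j,F_j)$ lies in some neighborhood of $(x,E^u(x),E^s(x))$. Finitely many of these neighborhoods cover a set of $\hat\mu$-measure larger than $1-\tau$.
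\end{proof}

We say that $j$ is \textbf{linked} if it has this property, lies more than $2\ell$ away from $n$ and from the ends of its window, and each of $[j-\ell,j-\ell/2]$ and $[j+\ell/2,j+\ell]$ contains at least $\ell/4$ isolated times. The added conditions exclude only $o(n)$ times.

\subsection{Main proposition}

\begin{prop}\label{main}
Assume that $f$ is not a limit of diffeomorphisms with homoclinic tangencies. Assume also that $f$ is not a limit of diffeomorphisms with heterodimensional cycles, or that its ergodic maximal measures all have the same index. If a typical sequence consists of periodic orbits, $g^nx_0=x_0$, then
$$|\det(D_{x_0}g^n-I)|\to\infty.$$
\end{prop}

\begin{proof}
There is $r$ such that the excluded bifurcations do not occur for the smooth diffeomorphisms in some $C^r$ neighborhood $\mathcal V$ of $f$. Times are taken modulo $n$ and $\rho=\rho_n$.

\medskip
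\underline{\textit{Step 1:}} perturbations.
For isolated $i$ the closed balls $B_i=B(x_i,\rho/3)$ are at mutual distances larger than $\rho/3$. With a bump function one builds a diffeomorphism supported in $B_i$, and $O(\rho)$-close to the identity in the $C^r$ topology, of either of the following kinds:
\begin{itemize}
\item it sends a given point of $B(x_i,\rho^{r+1})$ to another one;
\item it fixes $x_i$ and has there any given derivative whose entries differ by at most $\rho^r$ from those of $I$, in an orthonormal frame.
\end{itemize}
If $\phi$ is a product of such maps in distinct balls, then $\phi\circ g\in\mathcal V$ for large $k$, whatever their number.

\medskip
\underline{\textit{Step 2:}} connections.
Let $j,j'$ be linked, with saddles $p,p'$, and let $j+2\ell<j'\leq j+n$. Take the point $y^+$ of $j$ and the point $y^-$ of $j'$, and put $\ell_0=(\log n)^3$. The points $g^iy^+$ and $g^{-i}y^-$ with $-\infty<i\leq\ell_0$, together with the orbits of $p_g$ and $p'_g$, are covered by $O(\ell_0)$ sets of diameter $\rho/5$, because they converge exponentially to these orbits. So they meet only $O(\ell_0)$ of the balls $B_i$. Call the other isolated times \emph{free}. For $\ell_0<i\leq\ell$ the point $g^iy^+$ is within $\rho^{r+1}$ of $x_{j+i}$, so it lies in no ball other than $B_{j+i}$. The same holds for $g^{-i}y^-$ and $x_{j'-i}$.

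Choose free times $j+i$ and $j'-i'$ with $i,i'\in[\ell/2,\ell]$. In their balls use maps of the first kind, sending $g^iy^+$ to $x_{j+i}$ and $x_{j'-i'}$ to $g^{-i'}y^-$. Then $\phi\circ g$ has an orbit which comes from the orbit of $p_g$, coincides with $(x_\cdot)$ between these two times, and tends to the orbit of $p'_g$.

\medskip
\underline{\textit{Step 3:}} the index of $\mu$ is constant.
This needs a proof only when cycles are excluded. Suppose that two linked times $j<j'<j+n$ have saddles of different indices. They lie in different windows, so Step 2 applies to both $(j,j')$ and $(j',j+n)$. We use times which are free for both. The two connections then do not interfere, and we obtain a heterodimensional cycle in $\mathcal V$. Hence $\dim E_j$ is the same at all linked times. Letting $\tau\to0$, we see that $\dim E^u$ is $\mu$-almost everywhere a constant $u$, with $0<u<d$.

\medskip
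\underline{\textit{Step 4:}} growth of $u$-volumes.
Fix $\tau$ so small that at least $9n/10$ times are linked. For a finite invariant measure $\nu$, let $\Lambda_q(\nu)$ be the integral of the sum of the $q$ largest exponents. We claim that for linked $j$ with $\dim E_j=u$,
\begin{equation}\label{growth}
\|\wedge^uD_{x_j}g^n\|\geq e^{(\Lambda_u(\mu)-o(1))n}.
\end{equation}
Step 2 with $j'=j+n$ gives a homoclinic orbit of a saddle of index $u$. Among the free times strictly between the two perturbations, select the first and the last one of each window. Call them $j_0<\dots<j_s$, so that $s=O(\sqrt n)$, and let $L_i$ be the derivative of $g^{j_i-j_{i-1}}$ at $x_{j_{i-1}}$.

At these times insert maps of the second kind with derivatives $C_0,\dots,C_s$. The homoclinic orbit is unchanged. So are the tangent space $E$ of the unstable manifold just before $C_0$ acts, and the tangent space $F$ of the stable manifold just after $C_s$ acts. There is no tangency in $\mathcal V$, so $C_sL_s\cdots C_1L_1C_0E$ is transverse to $F$ for all allowed $C_i$. Lemma A of the Appendix gives
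$$\log\|\wedge^u(L_s\cdots L_1)\|\geq\sum_i\log\|\wedge^uL_i\|-O(\sqrt n\log^2n).$$
All but $o(n)$ times $i$ lie between the two selected times of a window on which $\dim E_i=u$. The sum on the right is therefore at least $\sum_{i=1}^n\log|\det Dg|_{E_i}|-o(n)$. By Proposition \ref{split}(2) this is $(\Lambda_u(\mu)-o(1))n$. As $j_s-j_0=n-o(n)$, we get (\ref{growth}).

\medskip
\underline{\textit{Step 5:}} the determinant.
Choose $j,j'$ as in Step 4 with $n/3\leq j'-j\leq2n/3$. Let $A$ and $B$ be the derivatives from time $j$ to $j'$ and from time $j'$ to $j+n$. It is enough to argue along subsequences. So we may assume that the two corresponding parts of the empirical measure converge to nonzero invariant measures with $\mu_A+\mu_B=\mu$.

Submultiplicativity over blocks of fixed large length gives
$$\|\wedge^qA\|\leq e^{(\Lambda_q(\mu_A)+o(1))n}\quad\text{for all }q.$$
By hyperbolicity $\Lambda_q(\mu_A)<\Lambda_u(\mu_A)$ for $q\neq u$. The same holds for $B$. By (\ref{growth}) both bounds are sharp for $q=u$. The second singular value of $\wedge^uA$ is $\|\wedge^{u-1}A\|\,\|\wedge^{u+1}A\|/\|\wedge^uA\|$, so it is exponentially smaller than the first. Up to exponentially small errors we thus have
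$$\frac{\wedge^uA}{\|\wedge^uA\|}=\langle v,\cdot\rangle v',\qquad\frac{\wedge^uB}{\|\wedge^uB\|}=\langle w,\cdot\rangle w'$$
for unit vectors $v,v',w,w'$. Inequality (\ref{growth}) for $BA$ and for $AB$ shows that $|\langle w,v'\rangle|$ and $|\langle v,w'\rangle|$ are at least $e^{-o(n)}$. Hence $|\tr\wedge^u(BA)|\geq e^{(\Lambda_u(\mu)-o(1))n}$. This term tends to infinity and is exponentially larger than all the others in
$$\det(I-BA)=\sum_{q=0}^d(-1)^q\tr\wedge^q(BA).$$
\end{proof}

\subsection{Branches of periodic points}
Let $(g_t)_{t\in[0,1]}$ be a smooth arc in $\Diff$. At a fixed point $x$ of $g_t^n$ put $\Delta(t,x)=\det(D_xg_t^n-I)$. A \textbf{branch} is a connected component of
$$\{(t,x):\ g_t^nx=x,\ |\Delta(t,x)|>1/2\}.$$
By the implicit function theorem it is a graph over a relatively open interval of $[0,1]$. We show that few branches can pass through one cell, even at different parameters. For single maps, related local counts of periodic points appear in \cite{B20}.

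\begin{lem}\label{branch}
Consider a $C^\infty$ bounded set of arcs and $\eta>0$. There is $\e>0$ such that, for large $n$ and each of these arcs, at most $e^{\eta n}$ branches contain a point with $|\Delta|\geq1$ whose segment lies in a given set of diameter $\e$.
\end{lem}

\begin{proof}
When $g_t^nx$ is close to $x$ we compute $g_t^nx-x$ and $\Delta$ in a chart of a fixed finite atlas. The first two derivatives of $g_t^n$ grow at most exponentially. By Newton's method, for every large constant $K$ the inequalities
\begin{equation}\label{newton}
|g_t^nx-x|\leq e^{-Kn},\qquad|\Delta(t,x)|\geq3/4
\end{equation}
imply that $g_t^n$ has a unique fixed point within $e^{-Kn/2}$ of $x$. This point lies on a branch and depends continuously on $(t,x)$. So a connected set on which (\ref{newton}) holds meets at most one branch.

Apply Lemma \ref{yom} to $(t,x)\mapsto(t,g_tx)$ and to charts of $[0,1]\times M$. The pairs $(t,x)$ with segment in the given set are covered by $Ce^{\eta n/3}$ parametrizations along which all iterates up to time $n$ have norm $\|\cdot\|_r\leq1$. Along them $D_xg_t^n$ is a product of $n$ matrices of norm $O(1)$, whose derivatives up to order $r$ are bounded by a constant $C_r$. By Leibniz's rule the derivatives of order $r$ of $\Delta$ and of $g_t^nx-x$ are at most $e^{Kn}$ for large $n$, where $K$ may be chosen independently of $r$.

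Cut each parameter cube into cubes of side about $e^{-3Kn/r}$. If $r$ is large there are at most $e^{\eta n/3}$ of them. On a small cube which contains a fixed point, the two functions are within $O(e^{-2Kn})$ of polynomials $P$ and $Q$ of degree less than $r$, with $P$ approximating $g_t^nx-x$. The part of this cube where $|P|\leq e^{-Kn}/2$ and $|Q|\geq7/8$ contains its fixed points with $|\Delta|\geq1$, and (\ref{newton}) holds on it. It is semialgebraic, with a number of connected components bounded in terms of $r$ and $d$.
\end{proof}

\subsection{Proof of Theorem \ref{fam}}
By Proposition \ref{generic} we may assume that $f$ satisfies (\ref{hyp}). Suppose that $f$ is as in Proposition \ref{main}, and that there are $f_k\to f$ with $h_{top}(f_k)\neq h$. Join $f$ and $f_k$ by smooth arcs which converge in $C^\infty$ to the constant arc.

Fix a large $k$ and orient its arc $(g_t)$ so that $h_{top}(g_0)>h_{top}(g_1)$. Choose $h'$ between these two numbers and within $1/k$ of the first. By Corollary \ref{open}, $g_0$ has a hyperbolic ergodic maximal measure. By Katok's theorem \cite{Kat,ACW} it then has a horseshoe with entropy larger than $h'$. So for arbitrarily large $n$ there are at least $e^{h'n}$ fixed points of $g_0^n$ with $|\Delta|>1$. They lie on distinct branches.

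A branch on which $|\Delta|>1$ everywhere is compact, so it reaches $t=1$. By Lemma \ref{branch} there are at most $e^{(h_{top}(g_1)+o(1))n}$ such branches. Hence, for some $n=n_k\geq k$, at least $e^{h'n}/2$ branches contain a point with $|\Delta|=1$. Choose one such point on each of them. Cut $[0,1]$ into $e^{o(n)}$ intervals of length at most $\exp(-n^{3/4})$, and take the interval which contains most of the chosen parameters. Let $\mathcal X_k$ be the corresponding family of periodic orbits.

The entropy is continuous at $f$, so $h'\to h$. Together with Lemma \ref{branch}, this shows that $(\mathcal X_k)$ is abundant. By Lemma \ref{typ} we get a typical sequence of periodic orbits with $|\Delta|=1$. This contradicts Proposition \ref{main}. \qed

\subsection{Proof of the Main Theorem and of Corollary \ref{dom}}
Suppose that $\mathcal U$ contains no diffeomorphism of the three kinds. Then $h_{top}$ is continuous on $\mathcal U$. Indeed it is upper semicontinuous everywhere, and it is lower semicontinuous at maps with zero entropy and at maps with a hyperbolic ergodic maximal measure. As it is not constant, there is a smooth arc $(f_t)$ in $\mathcal U$ with $h_{top}(f_0)>h_{top}(f_1)$. By continuity we may take this arc in the residual set of Theorem \ref{fam}.

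The set $\{t:\ h_{top}(f_t)=h_{top}(f_0)\}$ is closed. It is also open, by Theorem \ref{fam}, since $h_{top}(f_0)>0$. It thus contains $t=1$, a contradiction. This proves the Main Theorem.

Now let $f$ be entropy-dominant and consider an ergodic maximal measure with $u$ positive exponents. By Ruelle's inequality for $f$ and $f^{-1}$, we have $\lambda_u(f)\geq h_{top}(f)>0$ and some exponent is negative. A zero exponent would give $\lambda_{u+1}(f)\geq h_{top}(f)$ with $u+1\leq d-1$, which is excluded. So the measure is hyperbolic, and $u$ is the only $q\leq d-1$ with $\lambda_q(f)\geq h_{top}(f)$. The argument above, with the last assertion of Theorem \ref{fam}, then proves Corollary \ref{dom}. \qed

\appendix
\section*{Appendix}

We prove the linear algebra lemma used in Proposition \ref{main}. It says that robust transversality prevents cancellations in a product of matrices.

\begin{lemA}
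Let $E,F\subset\mathbb R^d$ be subspaces of dimensions $u$ and $d-u$, let $L_1,\dots,L_s\in GL_d(\mathbb R)$ and $0<\eta<1$. Assume that $C_sL_s\cdots C_1L_1C_0E+F=\mathbb R^d$ whenever all entries of all $C_i-I$ have modulus at most $\eta$. Then
$$\|\wedge^u(L_s\cdots L_1)\|\geq(\eta/4)^{d^2(s+1)}\prod_i\|\wedge^uL_i\|.$$
\end{lemA}

\begin{proof}
Let $v$ and $w$ be unit decomposable $u$-vectors spanning $E$ and $F^\perp$, and put
$$D=\langle w,\wedge^u(C_sL_s\cdots C_1L_1C_0)v\rangle.$$
This is a function of the $d^2(s+1)$ entries of the $C_i-I$. It is affine in each of them, since minors are. By assumption it does not vanish on the cube of half side $\eta$.

An affine function with no zero on $[-\eta,\eta]$ is bounded there by twice its modulus at $0$. Also, the maximum modulus of an affine function on $[-2,2]$ is at most $2/\eta$ times its maximum modulus on $[-\eta,\eta]$. Applying these two remarks one variable at a time, we get $|D|\leq(4/\eta)^{d^2(s+1)}|D(0)|$ on the cube of half side $2$.

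This cube contains all tuples of orthogonal matrices $C_i$. We choose them so that they successively align $E$, the leading singular $u$-planes of the $L_i$, and $F^\perp$. Then $|D|=\prod_i\|\wedge^uL_i\|$. Finally $|D(0)|\leq\|\wedge^u(L_s\cdots L_1)\|$.
\end{proof}

\end{document}
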